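\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\pa}{\partial}
\newcommand{\vt}{\vartheta}
\newcommand{\vp}{\varphi}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\wn}[1]{[\![#1]\!]}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\title[Nonlinear inviscid damping without symmetry]{Nonlinear inviscid damping near steady Euler flows without symmetry}
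\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove nonlinear asymptotic stability for a class of steady states of the two-dimensional Euler equation in bounded domains, with no symmetry assumption on the flow or the domain. The vorticity gradient is supported in an annulus of closed streamlines with monotone period, and we impose a spectral condition which is automatic for constant vorticity. For every small Gevrey perturbation supported in the annulus, the velocity and the stream function converge to those of a nearby steady state at the optimal rates $t^{-1}$ and $t^{-2}$, and the vorticity scatters. The theorem applies, for example, to the circulating potential flow in every smooth doubly connected domain. The proof takes the instantaneous stream function as a coordinate and controls the echoes with a space-time scaling vector field.
\end{abstract}

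\maketitle
\tableofcontents

\section{Introduction and main results}

Let $D\subset\R^2$ be a smooth bounded domain. We are concerned with the long-time behavior of the incompressible Euler equation
\begin{equation}\label{euler}
 \pa_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\psi,\qquad
 \Delta\psi=\omega,\qquad \omega|_{t=0}=\omega_0 .
\end{equation}
Here $\psi$ vanishes on the outer component of $\pa D$ and is constant on each inner component, around which the circulation is conserved. Smooth data generate global smooth solutions \cite{Kato}. We say that a function \emph{satisfies the boundary conditions} if it vanishes on the outer component and is constant, with zero flux, on each inner component. Let $G$ be the inverse of $\Delta$ under these conditions. We fix a smooth steady state $(\psi_*,u_*,\omega_*)$ and study solutions with the same inner circulations, so that $\psi=\psi_*+G(\omega-\omega_*)$.

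Dahne and Jia \cite{DJ} recently proved sharp decay estimates for the \emph{linearized} equation at the dipole $\cos x+\cos y$ on the torus, a steady state which is neither a shear flow nor radial. To our knowledge, \emph{nonlinear} asymptotic stability has been established only for steady states with a continuous symmetry. The purpose of this paper is to remove that restriction.

Let $A\subset D$ be a closed annulus foliated by closed streamlines on which $u_*\ne0$. On $A$ we use the coordinates $H=\psi_*$ and $\theta\in\R/2\pi\mathbb Z$, the normalized flow time, so that
\[
 u_*\cdot\nabla=b(H)\,\pa_\theta,\qquad b>0 .
\]
On $A$ we have $\omega_*=F(H)$ for some function $F$. For $\re z>0$ set
\[
 \cT(z)=(z+u_*\cdot\nabla)^{-1}\,u_*\cdot\nabla .
\]
On functions with compact support in the interior of $A$, this family extends continuously to $\re z\ge0$ as operators from $H^1$ to $H^{-1}$; see Section~\ref{sec:lap}. We fix $1<s<1.001$ and make three assumptions.
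\begin{enumerate}
\item[(A1)] $b'\neq0$ on $A$.
\item[(A2)] $\omega_*$ is of Gevrey class $s$, and $\nabla\omega_*$ is supported in the interior of $A$.
\item[(A3)] For $\re z\ge0$, the Rayleigh equation $f=G\,\cT(z)(F'f)$ has no nonzero solution in $H^1(D)$.
\end{enumerate}

\begin{theorem}\label{main}
Assume \textup{(A1)--(A3)}. Let $K_0$ be a closed annulus in the interior of $A$, bounded by streamlines and containing $\supp\nabla\omega_*$, and let $R_0>0$. There is $\epsilon_0>0$ with the following property. If $\omega_0-\omega_*$ is supported in $K_0$ and
\begin{equation}\label{data}
 \epsilon:=\sup_\alpha\frac{\|\pa^\alpha(\omega_0-\omega_*)\|_{L^\infty}}{R_0^{|\alpha|}\,|\alpha|!^s}<\epsilon_0,
\end{equation}
then there are a smooth steady state $(\psi_\infty,u_\infty,\omega_\infty)$ and a smooth function $\omega_+$ such that the solution of \eqref{euler} has the following properties.
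\begin{enumerate}
\item[(i)] For $t\ge0$ and $1<p<\infty$,
\begin{equation}\label{rates}
 \|u(t)-u_\infty\|_{L^p}\le\frac{C_p}{1+t},\qquad
 \|\psi(t)-\psi_\infty\|_{L^p}\le\frac{C_p}{(1+t)^2}.
\end{equation}
\item[(ii)] If $\Pi_t$ is the flow of $u_\infty$, then $\|\omega(t)\circ\Pi_t-\omega_+\|_{L^\infty}\le C(1+t)^{-1/2}$.
\item[(iii)] $\|u_\infty-u_*\|_{C^1}+\sup_{t\ge0}\|u(t)-u_*\|_{L^\infty}\to0$ as $\epsilon\to0$.
\item[(iv)] Suppose that $\omega_0(\Sigma)\ne\omega_0(\pa\Sigma)$ for some closed disk $\Sigma\subset K_0$. Then $\{\omega(t)\}_{t\ge0}$ is not precompact in $L^2$, and for $p=2$ both rates in \eqref{rates} are attained as $t\to\infty$.
\end{enumerate}
The constants $C,C_p$ do not depend on $\omega_0$.
\end{theorem}

If $\omega_*$ is constant, then (A2) and (A3) are trivial. This gives unconditional results.

\begin{corollary}\label{cor}
Theorem~\ref{main} applies in each of the following cases.
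\begin{enumerate}
\item[(a)] $D$ is any smooth doubly connected domain, $u_*\neq0$ is irrotational, and $A$ is any annulus of streamlines avoiding at most one exceptional streamline.
\item[(b)] $D$ is simply connected, $\omega_*=1$, and $A$ is any annulus satisfying \textup{(A1)}. Such annuli exist, for instance, whenever $D$ is invariant under a rotation of finite order at least three and is not a disk.
\end{enumerate}
In both cases the vorticity orbit fails to be precompact in $L^2$ for an open and dense subset of the ball \eqref{data}.
\end{corollary}

\begin{remark} Some comments on the hypotheses and the scope are in order.
\begin{enumerate}
\item Assumptions (A1)--(A3) correspond to those of \cite{IJacta,MZ} for shear flows: monotonicity, a compactly supported vorticity gradient, and a spectral condition. Neither $D$ nor $u_*$ needs to be close to a symmetric one.
\item Condition (A3) holds when $F'$ is small. If $F'$ does not change sign, it follows from the absence of eigenvalues of the linearized operator on functions with zero streamline averages; see Remark~\ref{rem:eig}.
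\item The flow may have elliptic points and separatrices outside $A$, but the vorticity must be constant near them. Thus the theorem does not cover the dipole of \cite{DJ} itself, or vortices with nonconstant vorticity at the center.
\item We have not optimized the Gevrey index. For shear flows the natural threshold is $s=2$ \cite{DM,IJcmp}, and our proof does not reach it.
\item \v Sver\'ak conjectured that generic vorticity orbits are not precompact in $L^2$; see \cite{DE}. Corollary~\ref{cor} confirms this behavior locally, within the class \eqref{data}, in every smooth doubly connected domain.
\end{enumerate}
\end{remark}

\subsection{Background and related results}
Bedrossian and Masmoudi \cite{BM} proved nonlinear inviscid damping near the Couette flow, after the work of Mouhot and Villani \cite{MV} on Landau damping. Ionescu and Jia treated the Couette flow in a channel \cite{IJcmp} and the point vortex \cite{IJpv}. Monotone shear flows were handled by Ionescu and Jia \cite{IJacta} and by Masmoudi and Zhao \cite{MZ}. More recently, He, Iyer and Zhao \cite{HIZ} allowed perturbations of the Couette flow that only vanish to infinite order at the walls, and Guo and Luo \cite{GL} obtained asymptotic stability of shear flows in the infinite channel, where vorticity escapes to infinity. In periodic channels some regularity is necessary, by results of Lin and Zeng \cite{LZ} and Deng and Masmoudi \cite{DM}.

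The linear theory for shear flows and vortices is well developed; see \cite{WZZ,BCV,BCJ} and the references in \cite{DJ}. Much less is known without symmetry. Lin and Xu \cite{LX} proved linear damping in a time-averaged sense, and \cite{DJ} gives optimal linear rates for the dipole. On the nonlinear side, Drivas, Elgindi and Jeong \cite{DEJ} showed that twisting persists near stable steady states and creates small scales, without identifying a limit. In the related kinetic problem with trapped trajectories, Chaturvedi and Luk \cite{CL} and Faou, Rousset and Seetohul \cite{FRS} proved nonlinear phase mixing on long but finite time intervals, using action-angle variables adapted to the solution.

\subsection{New difficulties and ingredients}
Near a shear flow, a Fourier mode $(\ell,\xi)$ of the profile produces a burst of velocity at time $\xi/\ell$. The burst excites the mode $(\ell-1,\xi)$, which bursts later, and so on. The Fourier multipliers of \cite{BM} rely on the conservation of $\xi$ along this chain of echoes. Without symmetry, $G$ couples the angular modes with coefficients of size one, and $\xi$ is no longer conserved. A similar loss of structure is pointed out in \cite{FRS}. In addition, the shape of the limiting streamlines is not known in advance.

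Our first ingredient is the vector field
\[
 S=t\pa_t-\frac{b}{b'}\pa_H .
\]
It annihilates the phase $\theta-tb(H)$. Its commutator with $\Delta$ contains no factor of $t$, in contrast with the field $\pa_H+tb'\pa_\theta$ of the usual vector field method (see \cite{WZZhu,CL}). The field $S$ is the time-domain form of the adapted spectral derivative used for linear problems in \cite{BCJ,DJ}. We propagate Gevrey regularity with respect to $S$, $\pa_t$ and $\pa_\theta$.

The second ingredient is the classical change of variables of von Mises and Dubreil-Jacotin, which takes the stream function as a coordinate. We apply it to the \emph{time-dependent} stream function. The nonlinearity then becomes a Poisson bracket in $(H,t)$, which can be written in terms of our vector fields with bounded coefficients.

The third ingredient is a double divergence structure of this bracket, the analogue of the Reynolds stress form of \eqref{euler}. It gains a factor $t^{-1}$ in weak norms. Because of this gain, we never have to follow individual echoes.

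\subsection{Main ideas of the proof}
We work on intervals $[T,T^{1+c}]$ and compare the solution with a time-independent background. Let $f$ denote the perturbation of the stream function. We show that $f$, $\nabla f$ and $\nabla^2f$ have sizes $T^{-2}$, $T^{-1}$ and $1$ in a Gevrey norm, up to small powers of $T$. As in \cite{MV,GNR}, the Gevrey radius decreases in time. For derivatives of order $n$, this acts as a damping at rate $\nu\approx n/T$.

The bound on $\nabla^2f$ comes from the transport equation. For $f$ and $\nabla f$ we distinguish two ranges of $n$. In the low range, one more application of $S$ costs less than $T$. The identity $t\pa_t=S+(b/b')\pa_H$ then makes the time derivative a perturbation, and an elliptic estimate at fixed time suffices. In the high range, which contains the echoes, $\nu^{-1}$ is at most a small power of $T$. We may therefore lose powers of $\nu^{-1}$ in the nonlinear terms. The linear commutators allow only a loss smaller than $\nu^{-1}$, and this is what the limiting absorption principle provides.

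At the end of each interval we replace the background by a time average of the solution. This recovers the powers of $T$ lost along the way, and the argument can be repeated.

\subsection{Organization and notations}
Section~\ref{sec:coord} contains the coordinates, the equations and the Gevrey calculus. The linear estimates are in Section~\ref{sec:lap}. Section~\ref{sec:prop} controls the solution on one time interval, and Section~\ref{sec:new} constructs the next background. The main results are proved in Section~\ref{sec:proof}.

We fix
\[
 \sigma=1.001,\qquad\delta=10^{-2},\qquad\beta=10^{-3},\qquad c=10^{-7}.
\]
Choose closed annuli $K_1,K_2,K_3$ bounded by streamlines of $\psi_*$, such that each of $K_0,K_1,K_2,K_3,A$ lies in the interior of the next. Choose cutoffs $\chi_0,\chi,\chi_1$, which are functions of $H$ of Gevrey class $s$ with values in $[0,1]$, as follows. The function $\chi$ equals one near $K_1$ and is supported in the interior of $K_2$. The function $\chi_0$ equals one on $K_1$ and is supported in the interior of $\{\chi=1\}$. The function $\chi_1$ equals one near $K_2$ and is supported in $K_3$. By elliptic regularity, $\psi_*$ is of Gevrey class $s$ near $A$, and we choose $\theta$ in the same class.

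We write $|g|_k=\|g\|_{C^{k+\beta}}$. For $k=0,1,2$ the norm is taken on $\overline D$. For $k=-1,-2$ it is the norm of $B^{k+\beta}_{\infty,\infty}(\R^2)$, and it is applied only to distributions supported in $K_3$. Constants in $\lesssim$ depend only on the steady state and the choices just made. A repeated index $i$ is summed over $\{H,\theta\}$.

\section{Coordinates and bounds in Gevrey norms}\label{sec:coord}

\subsection{The von Mises variables}
Let $I(H)$ be a primitive of $1/b$. Then $(I,\theta)$ are symplectic coordinates on $A$, so that $\nabla^\perp\psi\cdot\nabla=\psi_I\pa_\theta-\psi_\theta\pa_I$. Given a function $\vp$ on $D$ which is small in $C^1(K_2)$, set
\[
 r=I(H)-\chi\vp/b .
\]
Let $\Theta$ be the diffeomorphism of $D$ which sends the point $(H,\theta)$ to the point with action $r$ and angle $\theta$, and which is the identity outside $\supp\chi$. We parametrize stream functions by
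\begin{equation}\label{vm}
 \psi\circ\Theta=\psi_*+(1-\chi)\vp,\qquad\text{and set}\qquad\varpi=\omega\circ\Theta .
\end{equation}
At each point, \eqref{vm} is a scalar equation for $\vp$. It has a unique small solution when $\psi-\psi_*$ is small in $C^1(K_2)$, and the $C^1(K_2)$ norms of $\vp$ and $\psi-\psi_*$ are comparable. Where $\chi=1$, the coordinate $H$ is the value of $\psi$. Where $\chi=0$, we have $\vp=\psi-\psi_*$. Define
\[
 \{g,h\}=g_Hh_t-g_th_H .
\]

\begin{lemma}\label{lem:vm}
There are functions $\Gamma^0,\Gamma^1$ of Gevrey class $s$, vanishing for $x\notin K_2$, such that
\begin{equation}\label{ell}
 \varpi=\cE[\vp]:=\omega_*+\Delta\vp+\dv\Gamma^1(x,\vp,\nabla\vp)+\Gamma^0(x,\vp,\nabla\vp).
\end{equation}
Moreover, $\cE[0]=\omega_*$ and $\cE'[0]=\Delta-F'$. On $\{\chi=1\}$ we have $\cE[\vp]=L_r-\pa_iL_{r_i}$ for a function $L(\theta,r,r_H,r_\theta)$ of Gevrey class $s$, and \eqref{euler} takes the form
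\begin{equation}\label{tr0}
 \pa_\theta\varpi+\{r,\varpi\}=0 .
\end{equation}
\end{lemma}
\begin{proof}
Changing variables by $\Theta$, write $\frac12\int_A|\nabla\psi|^2=\int\mathcal L(H,\theta,\vp,\nabla\vp)\,dHd\theta$. Put $\Psi=H+(1-\chi)\vp$. A variation $\dot\vp$ gives $\dot\psi\circ\Theta=\dot\Psi-\Psi_H\dot r/r_H$, and the area element is $r_H\,dHd\theta$. For $\dot\vp$ supported in the interior of $A$, the variation of the energy is therefore
\[
 -\int\omega\dot\psi=-\int\mu\,\varpi\,\dot\vp\,dHd\theta,\qquad
 \mu=(1-\chi)r_H+\frac\chi b\Psi_H=\frac1b-\vp\Big[\frac{\chi\chi'}b+(1-\chi)\Big(\frac\chi b\Big)'\Big].
\]
Hence $\mu\varpi=\pa_i\mathcal L_{\vp_i}-\mathcal L_\vp$. As $\mu$ does not depend on $\nabla\vp$, division by $\mu$ preserves the divergence form. Outside $\supp\chi$ the resulting expression equals $\omega_*+\Delta\vp$, and \eqref{ell} follows.

At $\vp=0$ we have $\dot\psi=\dot\vp$, so $\dot\varpi=\Delta\dot\vp+bF'\dot r=(\Delta-F')\dot\vp$. Where $\chi=1$, the energy density is a function $L(\theta,r,r_H,r_\theta)$, and the variation equals $\int\varpi\dot r\,dHd\theta$. In the same region a fluid particle satisfies $d\theta/dt=\psi_I=1/r_H$ and $dH/dt=\psi_t=-r_t/r_H$. This gives \eqref{tr0}.
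\end{proof}

\subsection{Backgrounds and adapted vector fields}
We fix a small $\eta>0$.

\begin{definition}
Let $R\ge1$ and $\kappa\le\eta$. An \emph{$(R,\kappa)$-background} is a pair of smooth functions $(\Phi,\Omega)$ on $\overline D$ such that $\Phi$ satisfies the boundary conditions, $\Omega-\omega_*$ is a function of $H$ supported in $K_1$, and
\[
 \|\pa^\alpha\Phi\|_{C^{10}(K_2)}+\|\pa^\alpha(\Omega-\omega_*)\|_{C^{10}(K_2)}\le\kappa R^{|\alpha|}|\alpha|!^\sigma\qquad\text{for all }\alpha .
\]
Its \emph{residual} is $e=\cE[\Phi]-\Omega$.
\end{definition}

Given a background, define on $A$
\[
 \bar r=I-\frac{\chi\Phi}b,\qquad \frac1{y(H)}=\frac1{2\pi}\int_0^{2\pi}\bar r_H\,d\theta,\qquad
 \vt=y\int_0^\theta\bar r_H\,d\theta' .
\]
By (A1), $(y,\vt)$ are coordinates on $A$. They are close to $(b,\theta)$, and equal to $(b,\theta)$ outside $\supp\chi$. We write $\av g$ for the average in $\vt$ and set
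\[
 \cD=\pa_\vt+y^{-1}\pa_t,\qquad V=\chi_1y\pa_y,\qquad W=\chi_1\pa_\vt,\qquad S=t\pa_t-V .
\]
The letter $Z$ denotes one of $S,\pa_t,W$, and $Z^\gamma$ denotes a product of $|\gamma|$ such fields in any order. These fields preserve the boundary conditions. On $K_2$ they commute with $\cD$ and $\pa_\vt$, and their only nonzero commutator is $[\pa_t,S]=\pa_t$. On $K_2$ we also have $\pa_H=(y'/y)(t\pa_t-S)+\vt_HW$, and hence
\begin{equation}\label{null}
 \{g,h\}=\frac{y'}y\,(g_t\,Sh-h_t\,Sg)+\vt_H\,(h_t\,Wg-g_t\,Wh).
\end{equation}
The terms containing the factor $t$ have cancelled. Finally, set
\[
 m=\frac1{y\bar r_H},\qquad a=\frac{\Omega'(H)}{b\bar r_H},\qquad P=\cE'[\Phi]+a .
\]
For the background $(0,\omega_*)$ we have $a=F'$ and $P=\Delta$. In general the coefficients of $P-\Delta$ are supported in $K_2$ and are $O(\eta)$ in $C^4$. Schauder theory and a Neumann series give an inverse $P^{-1}$ under the boundary conditions, with
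\begin{equation}\label{Pinv}
 |P^{-1}g|_k\lesssim|g|_{k-2},\qquad k=0,1,2,\quad\supp g\subset K_3 .
\end{equation}
The same bound holds from $W^{k-2,p}$ to $W^{k,p}$ for $1<p<\infty$.

\subsection{The equations for the perturbation}
Suppose that $\varpi-\omega_*$ is supported in $K_1$, and put
\[
 f=\vp-\Phi,\qquad w=\varpi-\Omega,\qquad\rho=r-\bar r=-\chi f/b .
\]
Taylor expansion of \eqref{ell}, and multiplication of \eqref{tr0} by $m$, give
\begin{align}
 w&=(P-a)f+e+\cQ(f),\qquad\cQ(f)=\dv Q^1+Q^0,\label{w}\\
 \cD w&=-y^{-1}af_t-m\{\rho,w\}.\label{tr}
\end{align}
Here $Q^0,Q^1$ are functions of $(x,\Phi,\nabla\Phi,f,\nabla f)$, supported in $K_2$, which vanish to second order at $(f,\nabla f)=0$.

On $\{\chi=1\}$, let $\Lambda(H,\theta,\rho,\nabla\rho)$ be $L(\theta,\bar r+\rho,\nabla\bar r+\nabla\rho)$ minus its Taylor polynomial of degree one in $(\rho,\nabla\rho)$. Write $\Lambda^\rho$, $\Lambda^i$ and $\Lambda'$ for its partial derivatives in $\rho$, in $\rho_i$, and in the explicit variable $H$. At $(\rho,\nabla\rho)=0$, the functions $\Lambda^i$ vanish to first order and $\Lambda'$ vanishes to second order. Define
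\begin{equation}\label{YJ}
\begin{aligned}
 Y_1&=\chi_0\bar r_H^{-1}(\Lambda'+\rho e_H),& J_1&=\chi_0m\,\pa_i\{\rho,\Lambda^i\},\\
 Y_0&=Y_1+\chi_0\bar r_H^{-1}\pa_i(\rho_H\Lambda^i),& J_0&=-\chi_0m\,\pa_i\pa_H(\rho_t\Lambda^i).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:div}
For $k=0,1$, the functions $v_k=w+af-Y_k$ and $q_k=Y_k-e-\cQ(f)$ satisfy
\begin{equation}\label{sys}
 Pf=v_k+q_k,\qquad\cD v_k=\pa_\vt(af-Y_k)+J_k .
\end{equation}
\end{lemma}
\begin{proof}
The first equation is \eqref{w}. On $\{\chi=1\}$, Lemma~\ref{lem:vm} gives $w-e=\Lambda^\rho-\pa_i\Lambda^i$. At fixed $\theta$ we have $d\Lambda=\Lambda'dH+\Lambda^\rho d\rho+\Lambda^id\rho_i$ in the variables $(H,t)$. Taking the exterior derivative, we find
\[
 \{\rho,\Lambda^\rho\}+\{\rho_i,\Lambda^i\}=-\pa_t\Lambda' .
\]
Since $\{\rho,e\}=-\pa_t(\rho e_H)$, it follows that
\[
 -\{\rho,w\}=\pa_i\{\rho,\Lambda^i\}+\pa_t(\Lambda'+\rho e_H).
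\]
The left side is supported in $K_1$, so we may multiply by $\chi_0$. Also $\{\rho,\Lambda^i\}=\pa_t(\rho_H\Lambda^i)-\pa_H(\rho_t\Lambda^i)$. Thus $-m\{\rho,w\}=J_k+y^{-1}\pa_tY_k$ for both values of $k$. Now \eqref{tr} reads
\begin{equation}\label{sys2}
 y^{-1}\pa_tv_k+\pa_\vt w=J_k,
\end{equation}
which is the second equation in \eqref{sys}.
\end{proof}

\subsection{Gevrey norms}
We use the following standard fact about changes of vector fields.
\begin{quote}
$(*)$ Let $Z'_j=\sum_lc_{jl}Z_l+c_j$, where the coefficients may be matrices. Suppose that, in a fixed H\"older norm, all derivatives $Z^\gamma$ of order $n$ of the coefficients are bounded by $CR^nn!^\sigma$, and those of $g$ by $BR^nn!^\sigma$. Then the derivatives $Z'^\gamma g$ of order $n$ are bounded by $B(C'R)^nn!^\sigma$.
\end{quote}
Indeed, Leibniz's rule produces products $\prod j_l!^\sigma$ with $\sum j_l\le n$. The inequality $\prod j_l!^{\sigma-1}\le n!^{\sigma-1}$ reduces the claim to $\sigma=1$, where it follows from the majorant $((1-x)^{-1}\pa_x)^n(1-x)^{-1}|_{x=0}\le2^nn!$.

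Call a time-independent function $g$ \emph{admissible} if $\|\pa^\alpha g\|_{C^4(A)}\le C(CR)^{|\alpha|}|\alpha|!^\sigma$. All coefficients built above from the background are admissible, together with their first two derivatives. An \emph{admissible operator} is a differential operator in $x$ with admissible coefficients which are constant outside $K_3$.

Let $T$ be large, $T_+=T^{1+c}$, and $T\le T_*\le T_+$. With a large constant $C_1$, set
\[
 \lambda(t)=\frac{e^{-(t-T)/T_+}}{C_1R},\qquad M_n(t)=\frac{n!^\sigma}{\lambda(t)^n},\qquad\nu_n=\frac{n+1}{T_+}.
\]
Then
\begin{equation}\label{M}
 M_{n+1}=(n+1)^\sigma\lambda^{-1}M_n,\qquad\int_T^tM_n(\tau)\,d\tau\le2\nu_n^{-1}M_n(t).
\end{equation}
For a finite $N$, define
\[
 |g|_{n,k}(t)=\max_{|\gamma|=n}|Z^\gamma g(t)|_k,\qquad
 \|g\|_k=\max_{n\le N}\ \sup_{T\le t\le T_*}\frac{|g|_{n,k}(t)}{M_n(t)} .
\]
The norms of functions defined only on $K_2$, or only on $\{\chi=1\}$, are taken on that set.

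\begin{lemma}\label{lem:gev}
The following bounds hold uniformly in $N,T,T_*,R$ and in large $C_1$.
\begin{enumerate}
\item[(a)] $\|gh\|_0\lesssim\|g\|_0\|h\|_0$.
\item[(b)] Let $\mathcal P$ be admissible of order $l\le2$, and let $l-2\le k\le2$. Then $\|\mathcal Pg\|_{k-l}\lesssim\|g\|_k$, and for $|\gamma|=n\le N$,
\begin{equation}\label{comm}
 |[Z^\gamma,\mathcal P]g|_{k-l}\lesssim C_1^{-1}(n+1)^{1-\sigma}M_n\|g\|_k .
\end{equation}
Moreover, $\|P^{-1}g\|_k\lesssim\|g\|_{k-2}$ for $k=0,1,2$ and $g$ supported in $K_3$.
\item[(c)] Let $\Gamma$ be a fixed function of Gevrey class $s$ of $\mathbf X=(x,\Phi,\dots,\nabla^3\Phi,f,\nabla f)$, $x\in K_2$, vanishing to order $l\in\{0,1,2\}$ at $(f,\nabla f)=0$. If $\|f\|_1$ is small, then $\|\Gamma(\mathbf X)\|_0\lesssim\|f\|_1^l$.
\item[(d)] For $n<N$ we have $|\{g,h\}|_{n,0}\lesssim(n+1)^\sigma\lambda^{-2}M_n\|g\|_0\|h\|_0$ on $K_2$.
\end{enumerate}
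\end{lemma}
\begin{proof}
We have $\binom njM_jM_{n-j}=\binom nj^{1-\sigma}M_n$. Since $\binom nj\ge n2^{j-1}/j$ for $1\le j\le n/2$,
\begin{equation}\label{binom}
 \sum_{j=1}^{n-1}\binom nj^{1-\sigma}\lesssim n^{1-\sigma},\qquad
 \sum_{j=1}^{n-1}\binom njM_{j+1}M_{n-j+1}\lesssim n\lambda^{-2}M_n .
\end{equation}
The first bound gives (a). The second, together with \eqref{null} and the terms $j=0,n$, gives (d).

Commutation with $V$ or $W$ acts on the coefficients of $\mathcal P$ as a first-order matrix operator. By $(*)$, the $j$-fold commutators of $\mathcal P$ with the fields $Z$ have order at most $l$, and their coefficients are supported in $K_3$ and bounded in $C^4$ by $C(CR)^jj!^\sigma$. The left side of \eqref{comm} is therefore at most
\[
 CM_n\|g\|_k\sum_{j=1}^n\binom nj^{1-\sigma}(C/C_1)^j .
\]
This proves \eqref{comm} and the bound on $\mathcal Pg$. The bound on $P^{-1}g$ follows from \eqref{Pinv} after absorbing the commutator.

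For (c), Taylor's formula and (a) reduce us to $l=0$. For $1\le n\le N$ we have $|\mathbf X|_{n,0}\le\epsilon'M_n$ with $\epsilon'=C/C_1+C\|f\|_1$. The Fa\`a di Bruno formula gives
\[
 |\Gamma(\mathbf X)|_{n,0}\lesssim M_n\sum_{j=1}^n(C\epsilon')^j
 \sum_{\substack{n_1+\dots+n_j=n\\ n_1,\dots,n_j\ge1}}\Big(\frac{j!\,n_1!\cdots n_j!}{n!}\Big)^{\sigma-1}.
\]
Since $n_1\cdots n_j\le(n/j)^j\le\binom nj$, the fraction is at most $(n_1-1)!\cdots(n_j-1)!/(n-j)!$. By repeated use of \eqref{binom}, the inner sum is at most $C^j$. The series converges when $\epsilon'$ is small.
\end{proof}

\section{Limiting absorption principle}\label{sec:lap}
The estimates in this section use only that the background is $\eta$-close to $(0,\omega_*)$ in $C^{10}(K_2)$. For $h$ supported in $K_3$, let $\cK h$ be the solution of $\cD v=\pa_\vt h$ with $v(T)=0$. Let $\mathcal X$ be the space of $H^1$ functions supported in $K_3$. We call an operator \emph{causal} if its output up to any time $t$ depends only on its input up to time $t$.

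\begin{lemma}\label{lem:lap}
For $\eta$ small, $1-aP^{-1}\cK$ has a bounded causal inverse on $L^2((T,\infty);\mathcal X)$. The function $v=\cK(1-aP^{-1}\cK)^{-1}h$ satisfies
\begin{equation}\label{lap}
 \|v(t)\|_{L^2}\lesssim\|h\|_{L^2(T,t;H^1)},\qquad\|v(t)\|_{H^{-1}}\lesssim\|h\|_{L^1(T,t;L^2)} .
\end{equation}
\end{lemma}
\begin{proof}
\emph{Step 1: The free flow.} Let $(\ell,\xi)$ be the Fourier variables dual to $(\vt,y)$. Duhamel's formula gives
\[
 |\widehat{\cK h}(t,\ell,\xi-\ell t)|\le|\ell|\,U(\ell,\xi),\qquad U(\ell,\xi)=\int_T^\infty|\widehat{yh}(\tau,\ell,\xi-\ell\tau)|\,d\tau .
\]
Only $\ell\ne0$ contributes. We have $\|U\|_2\lesssim\|h\|_{L^1L^2}$. The identity $\int_\R\ell^2(\ell^2+(\xi-\ell\tau)^2)^{-1}d\tau=\pi$ and the Cauchy--Schwarz inequality give $\|\ell U\|_2\lesssim\|h\|_{L^2H^1}$. Using the identity once more, we obtain
\begin{equation}\label{free}
\begin{aligned}
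 \|\cK h\|_{L^\infty L^2}+\|\cK h\|_{L^2H^{-1}}&\lesssim\|h\|_{L^2H^1},\\
 \|\cK h\|_{L^\infty H^{-1}}+\|\cK h\|_{L^2H^{-1}}&\lesssim\|h\|_{L^1L^2}.
\end{aligned}
\end{equation}

\smallskip\noindent\emph{Step 2: The background $(0,\omega_*)$.} The Laplace transform turns $aP^{-1}\cK$ into $F'G\cT(z)$, where
\[
 \widehat{\cT(z)h}(\ell,\xi)=i\ell\int_0^\infty e^{-z\tau}\,\widehat{yh}(\ell,\xi+\ell\tau)\,d\tau .
\]
On the mode $\ell\ne0$ and for $\re z\ge0$, this is a Hilbert--Schmidt operator from $H^1$ to $H^{-1}$, of norm at most $C\int(\ell^2+\xi^2)^{-1}d\xi=C\pi/|\ell|$. It is continuous in $z$ by dominated convergence. It tends to zero as $|z|\to\infty$, because it is multiplication by $i\ell y/(z+i\ell y)$.

Thus $F'G\cT(z)$ is a norm-continuous family of compact operators on $\mathcal X$ which vanishes at infinity. If $h=F'G\cT(z)h$, then $f=G\cT(z)h$ solves the equation in (A3), so $h=F'f=0$. By the Fredholm alternative, $(1-F'G\cT(z))^{-1}$ is bounded on $\re z\ge0$ and holomorphic on $\re z>0$. The Paley--Wiener theorem gives the bounded causal inverse.

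\smallskip\noindent\emph{Step 3: General backgrounds.} Conjugate by the diffeomorphism of $D$ which identifies the coordinates $(y,\vt)$ with $(b,\theta)$. It is close to the identity, and equal to it outside $\supp\chi$. The operator $\cK$ becomes that of Step~2, and $aP^{-1}$ becomes $O(\eta)$-close to $F'G$ as a map from $H^{-1}$ to $H^1$. A Neumann series gives the inverse.

The first bound in \eqref{lap} now follows from \eqref{free} and causality. For the second, write $v=\cK h+\cK(1-aP^{-1}\cK)^{-1}aP^{-1}\cK h$ and use both lines of \eqref{free}.
\end{proof}

\begin{remark}\label{rem:eig}
Step~2 shows that $G\cT(z)$ is uniformly bounded, so (A3) holds if $\|F'\|_{C^1}$ is small relative to this bound. Suppose instead that $F'$ does not change sign, and let $f$ solve the equation in (A3). If $z\ne0$ is imaginary, pair $\Delta f=\cT(z)(F'f)$ with $f$ and take imaginary parts, as in \cite[Section~3]{DJ}. This shows that the $\ell$th angular coefficient of $F'f$ vanishes where $z+i\ell b=0$. By Hardy's inequality, $\Delta f\in L^2$. For other $z$ this is immediate. Thus $\Delta f$, if nonzero, is an eigenfunction of the linearized operator with zero streamline averages.
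\end{remark}

The next two lemmas will be used for low and high derivatives, respectively. In both, $f$ satisfies the boundary conditions and $v,q,g$ are supported in $K_3$.

\begin{lemma}\label{lem:static}
If $Pf=v+q$ and $\pa_\vt(v-af)=g$, then for $k=0,1$,
\[
 |f|_k\lesssim|q|_{k-2}+|g|_{k-2}+|\av v|_{k-2}.
\]
The same holds with the norms of $W^{k,p}$ and $W^{k-2,p}$, $1<p<\infty$.
\end{lemma}
\begin{proof}
We have $Pf-(af-\av{af})=q+\av v+\pa_\vt^{-1}g$. The operators $\av\cdot$ and $\pa_\vt^{-1}$ are integrals of translations in $\vt$, so they are bounded on all these spaces. The map $f\mapsto f-P^{-1}(af-\av{af})$ is a compact perturbation of the identity, and by elliptic regularity its kernel does not depend on the space. For the background $(0,\omega_*)$ it is $1-G\cT(0)F'$, which is invertible by (A3). For a general background it differs from this by $O(\eta)$ in operator norm.
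\end{proof}

\begin{lemma}\label{lem:dyn}
Suppose that $Pf=v+q$ and $\cD v=\pa_\vt(af+h)+g$ on $[T,t]$, with $h$ supported in $K_1$. For $\nu>0$ set $\wn g_k=\sup_{T\le\tau\le t}e^{\nu(t-\tau)}|g(\tau)|_k$. Then for $k=0,1$,
\begin{align*}
 |f(t)|_k\lesssim{}&(1+\nu^{\beta/2-1})\big(\wn q_{k-2}+\wn h_0\big)\\
 &+(1+\nu^{-4})\Big(e^{\nu(t-T)}|v(T)|_{k-2}+\nu^{-1}\wn g_{k-2}+k\nu^{-1}\wn{af+h}_0\Big).
\end{align*}
\end{lemma}
\begin{proof}
Composition with $(y,\vt)\mapsto(y,\vt-y\tau)$ has norm $O((1+|\tau|)^3)$ on $C^{k-2+\beta}$. Hence the solution of $\cD v^0=g$ with $v^0(T)=v(T)$ satisfies
\begin{equation}\label{v0}
 \wn{v^0}_{k-2}\lesssim(1+\nu^{-3})\big(e^{\nu(t-T)}|v(T)|_{k-2}+\nu^{-1}\wn g_{k-2}\big).
\end{equation}
For $k=1$, we include $\pa_\vt(af+h)$ in $g$ and conclude by \eqref{Pinv}.

Let $k=0$. Put $v^1=v-v^0$ and $h^1=h+aP^{-1}(v^0+q)$. Then $v^1=\cK(1-aP^{-1}\cK)^{-1}h^1$ on $[T,t]$. By \eqref{Pinv} and \eqref{v0}, it suffices to show that
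\begin{equation}\label{v1}
 |v^1(t)|_{-2}\lesssim(1+\nu^{\beta/2-1})\wn{h^1}_0 .
\end{equation}
As $\wn{h^1}_0$ increases with $\nu$, we may assume $\nu\le1$. Mollification at a small scale $d$ splits $h^1$ into two pieces supported in $K_2$. One is $O(d^\beta|h^1|_0)$ in $L^2$, and the other is $O(d^{\beta-1}|h^1|_0)$ in $H^1$. Let $\Delta_j$, $j\ge0$, be the Littlewood--Paley projections. By \eqref{lap} and Bernstein's inequality,
\[
 \|\Delta_jv^1(t)\|_{L^\infty}\lesssim2^j\big(2^j\nu^{-1}d^\beta+\nu^{-1/2}d^{\beta-1}\big)\wn{h^1}_0 .
\]
Take $d$ to be a small multiple of $2^{-j}\nu^{1/2}$. The right side is then $O(2^{j(2-\beta)}\nu^{\beta/2-1})\wn{h^1}_0$, which proves \eqref{v1}.
\end{proof}

\section{Gevrey bounds on one time interval}\label{sec:prop}

\begin{definition}
A smooth solution \emph{satisfies $\mathbf H(T,R,\kappa)$} if $\vp$ is defined near time $T$ and there is an $(R,\kappa)$-background with the following properties.
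\begin{enumerate}
\item[(H1)] The residual is supported in $K_2$, and $\|\pa^\alpha e\|_{C^4}\le T^{-2+\delta}R^{|\alpha|}|\alpha|!^\sigma$ for all $\alpha$.
\item[(H2)] $|f|_{n,k}(T)\le T^{k-2+\delta}R^nn!^\sigma$ for $k=0,1,2$ and all $n\ge0$.
\item[(H3)] At time $T$, each particle that started in $K_0$ is at a point $\Theta(H,\theta)$ with $H$ within distance $\kappa$ of $\psi_*(K_0)$.
\end{enumerate}
\end{definition}

We take $\eta$ so small that the closed $\eta$-neighborhood of $\psi_*(K_0)$ lies in the interior of $\psi_*(K_1)$. On each side of the annulus formed by the particles in (H3), the vorticity keeps its initial constant value. So (H3) implies that $w(T)$ is supported in $K_1$.

\begin{proposition}\label{prop:prop}
Let $C_1$, and then $T$, be sufficiently large. Assume $\mathbf H(T,R,\kappa)$ with $R\le T^c$ and $\kappa\le\eta/2$. Then $\vp$ is defined on $[T,T_+]$, and \textup{(H3)} holds throughout this interval with $\kappa+T^{-1/2}$ in place of $\kappa$. For $T_*=T_+$ and every $N$, the norms $X_k=\|f\|_k$ satisfy
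\begin{equation}\label{boot}
 X_0\le T^{-2+11\delta},\qquad X_1\le T^{-1+4\delta},\qquad X_2\le T^{3\delta}.
\end{equation}
\end{proposition}
\begin{proof}
Fix $N>T^5+1$. All norms are finite and continuous in $T_*$, since the solution is smooth. By hypothesis, the conclusions hold with strict inequalities for $T_*=T$. We assume them on $[T,T_*]$ and improve them.

Along a particle path, $|dH/dt|\lesssim|f_t|\lesssim\lambda^{-1}X_0$. The total change of $H$ is therefore $O(T^{-1+12\delta})$, which improves (H3). Also $\vp=\Phi+f$ remains small in $C^1(K_2)$, so it can be continued. It remains to improve \eqref{boot}. We shall use that
\begin{equation}\label{loss}
 \nu_n^{-1}(n+1)^\sigma\lambda^{-2}\le T^{1+\delta}\quad(n\le T^5),\qquad\nu_n\ge T^3\quad(n>T^5).
\end{equation}

\smallskip\noindent\emph{Step 1: The nonlinear terms.} By (H1) and $(*)$, $\|e\|_2\lesssim T^{-2+\delta}$. Let $Q$ be any of $Q^0,Q^1,\Lambda',\rho_H\Lambda^i$. Lemma~\ref{lem:gev} and the chain rule give
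\begin{align*}
 \|Q\|_0&\lesssim X_1^2,&\|\nabla Q\|_0&\lesssim X_1X_2,&\|\pa_tQ\|_0&\lesssim X_1\|f_t\|_1,\\
 \|\Lambda^i\|_0&\lesssim X_1,&\|\nabla\Lambda^i\|_0&\lesssim X_2,&\|\pa_t\Lambda^i\|_0&\lesssim\|f_t\|_1 .
\end{align*}
Hence, for $k=0,1$,
\begin{equation}\label{nl}
 \|q_k\|_{k-2}+\|Y_k\|_{k-1}\lesssim T^{-2+8\delta},\qquad
 \|v_k\|_{k-1}+\|w\|_{k-1}\lesssim X_{k+1}+T^{-1}.
\end{equation}

We next bound $f_t$ with no loss of derivatives. By \eqref{sys} and \eqref{sys2},
\[
 Pf_t=y(J_k-\pa_\vt w)+\pa_tq_k .
\]
From \eqref{YJ} and the bounds above,
\begin{gather*}
 \|\pa_tq_k\|_{k-2}\lesssim(X_1+T^{-1})\|f_t\|_1,\\
 \|J_0\|_{-2}\lesssim X_1\|f_t\|_0,\qquad\|J_1\|_{-1}\lesssim X_1\|f_t\|_1+X_2\|f_t\|_0 .
\end{gather*}
Inverting $P$ for $k=0$ and for $k=1$, we get
\[
 \|f_t\|_0\lesssim T^{-1+4\delta}(1+\|f_t\|_1),\qquad
 \|f_t\|_1\lesssim T^{3\delta}(1+\|f_t\|_0)+T^{-1+4\delta}\|f_t\|_1 .
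\]
Since $\|t\|_0\lesssim T_+$, it follows that
\begin{equation}\label{ft}
 \|f_t\|_1\lesssim T^{3\delta},\qquad\|f_t\|_0\lesssim T^{-1+7\delta},\qquad\|Zf\|_0\lesssim T^{8\delta},\qquad\|J_k\|_{k-2}\lesssim1 .
\end{equation}

Define
\[
 E_k=\|q_k\|_{k-2}+\|Y_k\|_{k-1}+kX_0+\max_{n\le N}\frac{|v_k|_{n,k-2}(T)}{M_n(T)}+\max_{n\le N}\sup_t\frac{|J_k|_{n,k-2}}{\nu_nM_n}.
\]
For $n>T^5$, the last quotient is $O(T^{-3})$ by \eqref{loss} and \eqref{ft}. Let $n\le T^5$. For $k=1$, the quotient is $O(T^{1+\delta}X_0X_1)$ by Lemma~\ref{lem:gev}(d). For $k=0$, we use $\rho_t=t^{-1}(S\rho+V\rho)$ and $\|t^{-1}\|_0\lesssim T^{-1}$ to get
\[
 |\rho_t|_{n,0}\lesssim T^{-1}\big((n+1)^\sigma\lambda^{-1}X_0+X_1\big)M_n,
\]
so the quotient is $O(T^\delta X_1^2)$. The terms at time $T$ are controlled by (H2) and $v_k=Pf-q_k$. Altogether,
\begin{equation}\label{E}
 E_0\lesssim T^{-2+9\delta},\qquad E_1\lesssim T^{-1+\delta}.
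\end{equation}

\smallskip\noindent\emph{Step 2: Low derivatives of $f$ and $\nabla f$.} Let $k\in\{0,1\}$ and $|\gamma|=n$. All terms of \eqref{sys} are supported in $K_2$, so
\begin{equation}\label{sysn}
\begin{aligned}
 PZ^\gamma f&=Z^\gamma v_k+Z^\gamma q_k-[Z^\gamma,P]f,\\
 \cD Z^\gamma v_k&=\pa_\vt\big(aZ^\gamma f+[Z^\gamma,a]f\big)+Z^\gamma J_k-\pa_\vt Z^\gamma Y_k .
\end{aligned}
\end{equation}
Suppose that $(n+1)^\sigma\le T^{1-2c}$. Then $M_{n+1}\le3C_1T^{1-c}M_n$ and $\nu_n\le1$. From $t\pa_t=S+V$, the bound $\|v_k\|_{k-2}\lesssim X_k+E_k$, and \eqref{nl}, we get
\[
 |\pa_tZ^\gamma v_k|_{k-2}\lesssim\big(C_1T^{-c}(X_k+E_k)+T^{-1}X_{k+1}+T^{-2}\big)M_n .
\]
Averaging \eqref{sysn} gives $\pa_t\av{Z^\gamma v_k}=y\av{Z^\gamma J_k}$. By \eqref{M}, $|\av{Z^\gamma v_k}|_{k-2}\lesssim E_kM_n$. We apply Lemma~\ref{lem:static} to \eqref{sysn}, treating $y^{-1}\pa_tZ^\gamma v_k$ as a source. With \eqref{comm}, this gives
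\begin{equation}\label{low}
 |f|_{n,k}/M_n\lesssim(C_1^{-1}+C_1T^{-c})X_k+E_k+T^{-1}X_{k+1}+T^{-2}.
\end{equation}

\smallskip\noindent\emph{Step 3: High derivatives of $f$ and $\nabla f$.} Suppose that $(n+1)^\sigma>T^{1-2c}$, and let $\nu=n/T_+$. Then $M_n(t)=e^{\nu(t-\tau)}M_n(\tau)$. Lemma~\ref{lem:dyn} applied to \eqref{sysn}, together with \eqref{comm}, gives
\[
 |f|_{n,k}/M_n\lesssim C_1^{-1}n^{1-\sigma}(1+\nu^{\beta/2-1})X_k+(1+\nu^{-5})E_k .
\]
Since $n\gtrsim T^{(1-2c)/\sigma}$, we have $\nu^{-5}\le T^\delta$ and
\[
 n^{1-\sigma}\nu^{\beta/2-1}=n^{\beta/2-\sigma}\,T_+^{1-\beta/2}\lesssim T^{3c-\frac\beta2(1-\frac1\sigma)}\le1 .
\]
We combine this with \eqref{low} and take the supremum over $n$ and $t$. Choosing $C_1$ and then $T$ large, we absorb the terms containing $X_k$ and obtain $X_k\lesssim T^\delta E_k+T^{-1}X_{k+1}+T^{-2}$. By \eqref{E},
\begin{equation}\label{imp}
 X_0\lesssim T^{-2+10\delta},\qquad X_1\lesssim T^{-1+3\delta}.
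\end{equation}

\smallskip\noindent\emph{Step 4: The vorticity.} By (H2) and \eqref{w}, $|w|_{n,0}(T)\lesssim T^\delta M_n(T)$. By \eqref{nl}, $\|w\|_0\lesssim T^{3\delta}$.

First let $n\le T^5$. Apply $Z^\gamma$ to \eqref{tr} and integrate along the free flow, which has norm $O(T_+^\beta)$ on $C^\beta$. By Lemma~\ref{lem:gev}(d), \eqref{M} and \eqref{loss},
\[
 |w|_{n,0}/M_n\lesssim T_+^\beta\big(T^\delta+T^{1+\delta}X_0(1+\|w\|_0)\big)\lesssim T^{2\delta}.
\]

Now let $T^5<n\le N$. By \eqref{null}, the operator $\mathcal U=m\{\rho,\cdot\}$ has the form $\sum_ZB_ZZ$, where each $B_Z$ is a combination of $S\rho,\rho_t,W\rho$ with admissible coefficients. We write
\[
 (\cD+\mathcal U)Z^\gamma w=-Z^\gamma(y^{-1}af_t)-[Z^\gamma,\mathcal U]w .
\]
The first term on the right is $O(M_n)$ in $C^\beta$, by \eqref{ft}. We sort the terms of the commutator by the number $j$ of derivatives falling on $B_Z$.
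\begin{itemize}
\item For $j=0$ we get $B_Z[Z^\gamma,Z]w$. Here $[Z^\gamma,Z]$ is a signed sum of at most $n$ products of length $n$. The contribution is $O(n\lambda^{-1}X_0\|w\|_0M_n)$.
\item For $1\le j<n$ we use $|B_Z|_{j,0}\lesssim M_{j+1}X_0$ and \eqref{binom}. The total contribution is $O(n\lambda^{-2}X_0\|w\|_0M_n)$.
\item For $j=n$ we use $\|B_Z\|_0\lesssim T^{8\delta}$, from \eqref{ft}. The contribution is $O(TM_n)$.
\end{itemize}
The right side is therefore $O(\nu_nM_n)$ in $C^\beta$. On the left,
\[
 \cD+\mathcal U=mr_H\big(\pa_t+r_H^{-1}\pa_\theta-r_H^{-1}r_t\pa_H\big).
\]
The spatial vector field here is $O(T^{3\delta})$ in $C^1$. Along its flow, $C^\beta$ norms grow at most at the exponential rate $CT^{3\delta}\le n/(2T_+)$. Integration gives $|w|_{n,0}\lesssim T^\delta M_n$.

We conclude that $\|w\|_0\lesssim T^{2\delta}$. By \eqref{w},
\[
 X_2\lesssim\|w\|_0+X_0+\|e\|_0+X_1X_2\lesssim T^{2\delta}.
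\]
Together with \eqref{imp}, this improves \eqref{boot} for large $T$.
\end{proof}

\section{Construction of the new background}\label{sec:new}
From now on $C_1$ is fixed, and constants may depend on it.

\begin{proposition}\label{prop:new}
Under the assumptions of Proposition~\ref{prop:prop}, the solution satisfies $\mathbf H(T_+,R_+,\kappa+T^{-1/2})$ with $R_+=Re^{C\sqrt{\log T}}$.
\end{proposition}
\begin{proof}
We work on the window $T_+/2\le t\le T_+$. The bounds of Section~\ref{sec:prop} hold there to all orders, and $M_n\le(CR)^nn!^\sigma$.

\smallskip\noindent\emph{Step 1: Time averages.} Fix $\zeta$ of Gevrey class $s$, supported in $(1/2,1)$, with $\int\zeta(t)\,dt/t=1$. Set
\[
 g^\sharp=\int g(t)\,\zeta(t/T_+)\,\frac{dt}t .
\]
To differentiate $g^\sharp$ by $V$ and $W$, replace each $V$ under the integral by $t\pa_t-S$. The field $t\pa_t$ commutes with $S$ and $W$, and can be moved onto $\zeta$ by integration by parts. Thus $|g|_{n,k}\le B(CR)^nn!^\sigma$ for all $n$ implies $|g^\sharp|_{n,k}\lesssim B(C'R)^nn!^\sigma$. As $V,W$ form a frame on $K_2$, $(*)$ gives
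\begin{equation}\label{avg}
 \|\pa^\alpha g^\sharp\|_{C^{12}(K_2)}\lesssim BR^{12}(C''R)^{|\alpha|}|\alpha|!^\sigma .
\end{equation}
Define
\[
 \Phi_+=\Phi+f^\sharp,\qquad\Omega_+=\Omega+\av{w^\sharp},\qquad f_+=f-f^\sharp .
\]
By \eqref{w}, $w^\sharp=(P-a)f^\sharp+e+\cQ(f)^\sharp$. The new residual is therefore
\begin{equation}\label{eplus}
 e_+=w^\sharp-\av{w^\sharp}+\cQ(f^\sharp)-\cQ(f)^\sharp,
\end{equation}
and it is supported in $K_2$. We apply \eqref{avg} to $f,Q^0,Q^1$ and find
\begin{equation}\label{inc}
 \|\pa^\alpha(f^\sharp,\av{w^\sharp})\|_{C^{10}(K_2)}+\|\pa^\alpha e_+\|_{C^4}\le T^{-2+13\delta}(CR)^{|\alpha|}|\alpha|!^\sigma .
\end{equation}
In particular, $(\Phi_+,\Omega_+)$ is a $(CR,\kappa+T^{-1/2})$-background. Since $Pf^\sharp$ is supported in $K_2$, we also have $|f^\sharp|_2\lesssim T^{-2+13\delta}$.

\smallskip\noindent\emph{Step 2: Improved amplitudes.} We claim that, on the window,
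\begin{equation}\label{amp}
 |f_+|_k\lesssim T^{k-2+5\beta}\quad(k=0,1,2),\qquad|e_+|_{-2}\lesssim T^{-2+5\beta}.
\end{equation}
Vorticity is transported, so $\|w\|_{L^\infty}\lesssim1$. Also $\|\nabla w\|_{L^\infty}\lesssim T_+|w|_{1,0}\lesssim T^2$. Interpolation gives $|w|_0\lesssim T^{2\beta}$. By \eqref{w}, $|f|_2+|v_1|_0\lesssim T^{2\beta}$. This proves \eqref{amp} for $k=2$.

For $k=0,1$, apply Lemma~\ref{lem:static} to the difference of \eqref{sys} at two times in the window. The residual $e$ cancels. Using $\pa_t\av{v_k}=y\av{J_k}$ and $t\pa_t=S+V$, and then averaging over one of the two times, we obtain
\begin{equation}\label{osc}
 |f_+|_k\lesssim\sup_t\Big(|q_k+e|_{k-2}+|Y_k|_{k-1}+T_+|J_k|_{k-2}+\frac{|Sv_k|_{k-2}+|v_k|_{k-1}}T\Big).
\end{equation}
For $k=1$, the last term $|v_1|_0/T$ is $O(T^{-1+2\beta})$. All other terms are $O(T^{-2+20\delta})$, by Step~1 of the proof of Proposition~\ref{prop:prop}. So \eqref{amp} holds for $k=1$, and $|f|_1\le|f_+|_1+|f^\sharp|_1\lesssim T^{-1+2\beta}$.

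With this improved bound on $|f|_1$ we get $|f_t|_0\lesssim T^{-1}(|Sf|_0+|f|_1)\lesssim T^{-2+2\beta}$. Then \eqref{YJ} gives
\[
 |q_0+e|_{-2}+|Y_0|_{-1}\lesssim T^{-2+4\beta},\qquad|J_0|_{-2}\lesssim T^{-3+4\beta},\qquad|v_0|_{-1}\lesssim T^{-1+2\beta}.
\]
Since $|Sv_0|_{-2}\lesssim T^{-2+12\delta}$, \eqref{osc} proves \eqref{amp} for $k=0$.

Finally, \eqref{sys2} gives $\pa_\vt w^\sharp=J_0^\sharp-y^{-1}(\pa_tv_0)^\sharp$. Integration by parts in time shows that $|(\pa_tv_0)^\sharp|_{-2}\lesssim T^{-3+12\delta}$. Thus $|w^\sharp-\av{w^\sharp}|_{-2}\lesssim T^{-2}$. The other terms in \eqref{eplus} are $O(T^{-2+4\beta})$ in the same norm. This proves \eqref{amp}.

\smallskip\noindent\emph{Step 3: Interpolation.} Let $m_n$ be either $\sup_t|f_+|_{n,k}$ or $\max_{|\alpha|=n}|\pa^\alpha e_+|_{-2}$, and let $B$ be the corresponding bound in \eqref{amp}. By Steps~1 and~2,
\begin{equation}\label{mn}
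 m_0\le B,\qquad m_n\le TB(CR)^nn!^\sigma .
\end{equation}
From any time in the window, each field $Z$ can be followed for time $1/4$, forward or backward, without leaving the window. Taylor's formula along these flows, or along translations in the case of $e_+$, gives
\begin{equation}\label{landau}
 m_{j+1}\le C_2(h^{-1}m_j+hm_{j+2}),\qquad0<h\le1/4 .
\end{equation}
Let $p=\lceil\sqrt{\log T}\rceil$ and $\Xi=e^{C_3p}$, with $C_3$ large. We claim that
\begin{equation}\label{mn2}
 m_n\le B(\Xi R)^nn!^\sigma\qquad\text{for all }n .
\end{equation}
For $n\ge p$ this follows from \eqref{mn}. Suppose that $n<p$ is the first index with $m_n>B(\Xi R)^n$. Then $m_n/m_{n-1}>\Xi R$. Taking $h=2C_2m_j/m_{j+1}$ in \eqref{landau}, we see that
\[
 \frac{m_{j+2}}{m_{j+1}}\ge(2C_2)^{-2}\,\frac{m_{j+1}}{m_j}\qquad\text{whenever}\qquad\frac{m_{j+1}}{m_j}\ge8C_2 .
\]
By iteration, $m_{2p}\ge B\big(\Xi R(2C_2)^{-4p}\big)^{2p}$. Since $T\le e^{p^2}$, this contradicts \eqref{mn} if $C_3$ is large. So \eqref{mn2} holds.

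Because $5\beta<\delta$ and $\Xi R\le T^{2c}$, the bound \eqref{mn2} for $e_+$ implies (H1) at time $T_+$, with $R_+=C\Xi R$.

\smallskip\noindent\emph{Step 4: The new vector fields.} Let $V_+,W_+$ be the fields associated with $\Phi_+$. The differences $V_+-V$ and $W_+-W$ are supported in $\supp\chi$. By \eqref{inc}, they are combinations of $V=t\pa_t-S$ and $W$ whose coefficients are $T^{-2+14\delta}$ times admissible functions. As $T_+T^{-2+14\delta}\le1$, we may apply $(*)$. Thus \eqref{mn2} holds for $f_+$ with the new fields, after multiplying $\Xi$ by a constant. This gives (H2) at time $T_+$. Condition (H3) was proved in Proposition~\ref{prop:prop}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{The initial time and the iteration}
We translate time so that the data are prescribed at a large time $T_0$, and we start with the background $(0,\omega_*)$, for which $e=0$. We claim that $\mathbf H(T_0,1,T_0^{-1/2})$ holds if $\epsilon$ is small, depending on $T_0$ and $R_0$. Only (H2) needs proof.

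Let $\epsilon\le1$. At time $T_0$, all time derivatives of $\omega-\omega_*$ are supported in $K_0$. For $g$ with this support, $Gg$ is the sum of a Newtonian potential and a function harmonic in $D$. Hence
\[
 \|\pa^\alpha\nabla Gg\|_{L^\infty(A)}\le C\|\pa^\alpha g\|_{L^\infty}+C^{|\alpha|+1}|\alpha|!\,\|g\|_{L^\infty}.
\]
Using this, the equation \eqref{euler}, and $\sum_l\binom nll!^s(n-l+1)!^s\le C(n+1)!^s$, induction on $j$ gives
\[
 \|\pa_t^j\pa^\alpha\omega(T_0)\|_{L^\infty(A)}\le B_0B_1^{|\alpha|}B_2^j\,(j+|\alpha|)!^s,
\]
provided that $B_0,B_1$ are large and $B_2\gg B_0B_1$. The stream function satisfies bounds of the same form on $A$, and its time derivatives satisfy them in $C^{2+\beta}(\overline D)$. By the implicit function theorem in Gevrey classes \cite{Komatsu}, applied to \eqref{vm},
\[
 |\vp|_{n,2}(T_0)\le C_{T_0}^{n+1}n!^s
\]
uniformly for small $\epsilon$. For each fixed $n$, the left side tends to zero with $\epsilon$. Since $s<\sigma$, it follows that $\sup_n|\vp|_{n,2}(T_0)/n!^\sigma\to0$ as $\epsilon\to0$. This proves the claim.

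Set $T_{j+1}=T_j^{1+c}$. If $T_0$ is large, then for every $j$,
\[
 \exp\Big(C\sum_{l<j}\sqrt{\log T_l}\Big)\le e^{C'\sqrt{\log T_j}}\le T_j^c,\qquad T_0^{-1/2}+\sum_{l\ge0}T_l^{-1/2}\le\frac\eta2 .
\]
So Propositions~\ref{prop:prop} and~\ref{prop:new} apply on every interval $[T_j,T_{j+1}]$. They produce backgrounds $(\Phi_j,\Omega_j)$ whose parameters $R$ are $T_j^{o(1)}$.

\subsection{The limiting steady state and scattering}
By \eqref{inc}, $(\Phi_j,\Omega_j)$ converges to a pair $(\Phi_\infty,\Omega_\infty)$, at the rate $O(T_j^{-2+14\delta})$ in every $C^l(K_2)$. The increments of $\Phi_j$ are harmonic outside $\supp\chi$ and satisfy the boundary conditions, so the same rate holds in every $C^l(\overline D)$. By (H1), $\cE[\Phi_\infty]=\Omega_\infty$.

Let $\Theta_\infty$ and $\psi_\infty$ correspond to $\Phi_\infty$ by \eqref{vm}. Then $\omega_\infty=\Omega_\infty(\psi_\infty)$ near $\Theta_\infty(K_1)$, and $\omega_\infty$ is locally constant elsewhere. Thus $\psi_\infty$ is a smooth steady state. We have $|\Phi_\infty|_2+\sup_t|\vp(t)|_1\lesssim T_0^{-1/2}$, and $T_0$ can be taken arbitrarily large as $\epsilon\to0$. This proves (iii). For the rest of the proof we fix $T_0$.

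From now on all notation refers to the background $(\Phi_\infty,\Omega_\infty)$, for which $e=0$. Lemmas~\ref{lem:div} and~\ref{lem:static} remain valid, since they do not use Gevrey regularity. We compare the vector fields with those of $\Phi_j$ on $[T_j,T_{j+1}]$, as in Step~4 of Section~\ref{sec:new}. Then \eqref{boot} gives, for every $n$ and all $t\ge T_0$,
\begin{equation}\label{glob}
 |f|_{n,k}\le C_nt^{k-2+15\delta}\quad(k=0,1,2),\qquad|w|_{n,0}\le C_nt^{15\delta}.
\end{equation}
By \eqref{tr} and \eqref{null}, $\|\cD Z^\gamma w\|_{L^\infty}\le C_\gamma t^{-2+30\delta}$. Hence each $Z^\gamma w$ is bounded, and $(Z^\gamma w)(t,y,\vt+yt)$ converges uniformly, at the rate $O(t^{-1/2})$. In particular, $|\nabla\varpi|+|\nabla\omega|\lesssim t$.

Let $w_+$ be the limit of $w(t,y,\vt+yt)$. In this moving frame $S$ and $W$ act as $t\pa_t-y\pa_y$ and $\pa_\vt$. Averaging over $[t,2t]$ against $dt/t$ identifies the limits of their products, applied to $w$, with the derivatives of $w_+$ by $-y\pa_y$ and $\pa_\vt$. So $w_+$ is smooth.

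On $\Theta_\infty(\{\chi=1\})$, the flow $\Pi_t$ is $\vt\mapsto\vt+yt$. Moreover,
\[
 \|\omega(t)\circ\Theta_\infty-\varpi(t)\|_{L^\infty}\lesssim t\|f(t)\|_{L^\infty}\lesssim t^{-1/2}.
\]
After undoing the translation of time, we obtain (ii) with $\omega_+=(\Omega_\infty+w_+)\circ\Theta_\infty^{-1}\circ\Pi_{T_0}$.

\subsection{Inviscid damping}
By \eqref{glob}, $|v_k|_{k-2}\to0$, so that $\av{v_k}(t)=-y\int_t^\infty\av{J_k}\,d\tau$. Let $\|\cdot\|_{k,p}$ denote the norm of $W^{k,p}$. Lemma~\ref{lem:static} and $t\pa_t=S+V$ give, for $k=0,1$,
\begin{equation}\label{sharp}
\begin{aligned}
 \|f\|_{k,p}\lesssim_p{}&\|q_k\|_{k-2,p}+\|Y_k\|_{k-1,p}+\|J_k\|_{k-2,p}+\int_t^\infty\|J_k\|_{k-2,p}\,d\tau\\
 &+t^{-1}\big(\|Sv_k\|_{k-2,p}+\|v_k\|_{k-1,p}\big).
\end{aligned}
\end{equation}
For $k=1$ we have $\|v_1\|_{L^\infty}\lesssim1$. By \eqref{glob} and \eqref{null}, all other terms are $O(t^{-2+30\delta})$. Hence $\|f\|_{1,p}\lesssim_pt^{-1}$ for every finite $p$.

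It follows that $\|f_t\|_{0,p}\lesssim t^{-1}(\|Sf\|_{0,p}+\|f\|_{1,p})\lesssim_pt^{-2}$. We use these two bounds with exponent $2p$ in \eqref{YJ}, and get
\[
 \|q_0\|_{-1,p}+\|Y_0\|_{-1,p}\lesssim_pt^{-2},\qquad\|J_0\|_{-2,p}\lesssim_pt^{-3},\qquad\|v_0\|_{-1,p}\lesssim_pt^{-1}.
\]
Also $\|Sv_0\|_{-2,p}\lesssim_pt^{-2+30\delta}$. Now \eqref{sharp} with $k=0$ gives $\|f\|_{0,p}\lesssim_pt^{-2}$. By \eqref{vm},
\[
 (\psi-\psi_\infty)\circ\Theta=(1-\chi)f+\psi_\infty\circ\Theta_\infty-\psi_\infty\circ\Theta .
\]
This function is $O(|f|)$, and its gradient is $O(|f|+|\nabla f|)$. This proves (i).

\subsection{Loss of compactness}
Under the hypothesis of (iv), choose $x_0\in\Sigma$ such that $\omega_0(x_0)$ is at distance $d>0$ from $\omega_0(\pa\Sigma)$. The flow carries $\Sigma$ to a topological disk $\Sigma_t\subset A$, and $x_0$ to a point $x_t\in\Sigma_t$. For large $t$, (H3) shows that the streamline of $\psi_\infty$ through $x_t$ is a closed curve which is not contractible in $A$. It must therefore meet $\pa\Sigma_t$. As $\omega_\infty$ is constant on this curve, $\|\omega(t)-\omega_\infty\|_{L^\infty}\ge d/2$. By (ii), $\omega_+\ne\omega_\infty$ and
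\[
 \|\omega(t)-\omega_\infty\|_{L^2}\to\|\omega_+-\omega_\infty\|_{L^2}>0 .
\]
By (i), $\omega(t)\rightharpoonup\omega_\infty$ in $L^2$. So the orbit is not precompact. Finally, integration by parts and $|\nabla\omega|\lesssim t$ give
\[
 \|\omega-\omega_\infty\|_{L^2}^2\lesssim t\,\|u-u_\infty\|_{L^2},\qquad
 \|u-u_\infty\|_{L^2}^2\le\|\psi-\psi_\infty\|_{L^2}\|\omega-\omega_\infty\|_{L^2}.
\]
These imply the lower bounds in (iv). The proof of Theorem~\ref{main} is complete.\qed

\subsection{Proof of Corollary~\ref{cor}}
In both cases $F'=0$, so only (A1) needs to be checked.

In case (a), let $z\mapsto\sum_nc_nz^n$ map a round annulus conformally onto $D$. Up to an affine change, $\psi_*=\log|z|$. The period is the derivative of the enclosed area with respect to $H$, so
\[
 \frac{2\pi}{b(H)}=2\pi\sum_nn^2|c_n|^2e^{2nH}.
\]
This function has positive second derivative. Hence $b'$ vanishes at most once.

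In case (b), suppose that $D$ has the stated symmetry. The rotation is a conformal automorphism of finite order of a simply connected domain, so its center lies in $D$. At the center, $\nabla\psi_*=0$ and $\nabla^2\psi_*$ is half the identity. The periods of the nearby streamlines thus tend to $4\pi$. A streamline of length $l$ enclosing area $\mathcal A$ satisfies $\oint|\nabla\psi_*|=\mathcal A$, so its period is
\[
 \oint|\nabla\psi_*|^{-1}\ge l^2/\mathcal A\ge4\pi .
\]
Equality holds only for circles. If the period were constant near the center, $\psi_*$ would be radial there. By analyticity it would be a radial quadratic polynomial throughout $D$, and $D$ would be a disk. Hence $b'\ne0$ on some annulus.

The hypothesis of Theorem~\ref{main}(iv) is an open condition. When $\omega_*$ is constant it is also dense: it suffices to add a small Gevrey bump at a point where $|\omega_0-\omega_*|$ is maximal, so as to create a strict extremum.\qed

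\end{document}
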